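# Quarter-pinched two-spheres: right-handedness and the sharp systolic inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic flow of every $1/4$-pinched Riemannian two-sphere lifts to a right-handed flow on $S^3$. The constant is optimal, and this settles a conjecture of Florio and Hryniewicz. We also prove that every such sphere satisfies $\ell_{\min}^2\le\pi\,\mathrm{Area}$, with equality exactly for Zoll metrics. Both results follow from one-sided bounds on how Birkhoff's return maps turn tangent vectors.

## 1. Introduction

All metrics are smooth. A metric on $S^2$ is *$\delta$-pinched* if its curvature $K$ is positive and $\min K\ge\delta\max K$. Its geodesic flow lifts to $S^3$, which we orient by the contact structure.

We use Ghys's notion of right-handedness [G] in the form given in [FH, §2.2]. Let $p,q$ be recurrent points on different orbits. Take orbit segments from $p$ and $q$, of durations $T,T'\to\infty$, whose endpoints converge to $p$ and $q$. Close them by short segments in flow boxes, slightly perturbed if necessary. Let $\ell(p,q)$ be the lower limit of their linking number divided by $TT'$. The flow is *right-handed* if:

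* **(R1)** $\ell>0$ almost everywhere, for every pair of ergodic measures not carried by the same periodic orbit;
* **(R2)** every periodic orbit has positive transverse rotation number in the Seifert framing.

By Ghys's theorem, every nonempty finite collection of periodic orbits of such a flow binds an open book whose pages are global surfaces of section.

**Previous results.** Florio and Hryniewicz [FH] proved right-handedness for $\delta\ge0.7225$ and asked for the optimal constant $\delta_0$. Their conjecture $\delta_0=1/4$ is recorded by Dehornoy and Rechtman [DR]. The latter proved the corresponding statement on $T^1S^2$ for spheres of revolution with $\delta>1/4$, and showed that $\delta_0\ge1/4$.

Let $\ell_{\min}$ be the length of a shortest closed geodesic. Abbondandolo, Bramham, Hryniewicz and Salomão proved $\ell_{\min}^2\le\pi\,\mathrm{Area}$ for $\delta>(4+\sqrt7)/8\approx0.83$ [ABHS1], for metrics near a Zoll metric [ABHS2], and for spheres of revolution [ABHS3]. The inequality fails for some positively curved metrics close to the Calabi–Croke sphere.

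**New results.** Let $r_-$ and $r_+$ be the minimum and maximum, over all unit vectors, of the time to the first conjugate point. By Sturm comparison, $1/4$-pinching implies $r_+\le2r_-$.

**Theorem A.** *If $K>0$ and $r_+\le2r_-$, the geodesic flow lifts to a right-handed flow on $S^3$. In particular this holds for every $1/4$-pinched metric, and $\delta_0=1/4$.*

**Theorem B.** *Every $1/4$-pinched metric on $S^2$ satisfies $\ell_{\min}^2\le\pi\,\mathrm{Area}$. Equality holds if and only if the metric is Zoll.*

Theorem A follows from a general criterion for flows with an annular global section, Theorem C in §3. The criterion compares orbits with polygons inscribed in a circle, for which the linking number becomes a nonnegative count of crossing sides. Theorem B uses the same turning estimates to write the return maps as flows of convex Hamiltonians.

We do not know whether $1/4$ is optimal in Theorem B. We also do not decide whether all dynamically convex Reeb flows are right-handed [HSS, Question 1].

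## 2. Turning under strip maps

Let $S=\mathbb R\times[0,\pi]\subset\mathbb C$, with $z=x+iy$. A *strip map* is an orientation-preserving diffeomorphism $F$ of $S$ that preserves each boundary line and commutes with a fixed horizontal translation. Choose an isotopy $F_t$ of strip maps from the identity to $F$, and extend it by $F_{t+1}=F_tF$.

Let $F_*(z,\psi)$ be the continuous determination of $\arg(DF(z)e^{i\psi})$ with $F_*(z,0)=0$ on $\partial S$. It increases with $\psi$, commutes with $\psi\mapsto\psi+\pi$, and obeys the chain rule. The *tilt* of $F$ is
$$\tau_F(z)=F_*(z,\pi/2)-\pi/2 .$$
On $\partial S$ we have $|\tau_F|<\pi/2$.

**Lemma 1.** *Let $\gamma:[0,1]\to S$ be an embedded arc starting transversally on the lower boundary. Let $\psi$ be the continuous argument of $\gamma'$ with $\psi(0)\in(0,\pi)$. If $\gamma(1)$ is strictly to the right of all other points of $\gamma$, then $\psi(1)\le\pi/2$. If it is strictly to their left, then $\psi(1)\ge\pi/2$.*

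*Proof.* Extend $\psi$ to a continuous argument of $\gamma(t)-\gamma(t')$ on the triangle $t'\le t$. For $t'=0$ it lies in $[0,\pi]$. In the first case it is less than $\pi/2$ at $(t',t)=(0,1)$, and it is never $\pi/2$ for $t'<t=1$. The second case is symmetric. ∎

Suppose that $Y_t=e^{i\phi_t}$ is a family of vector fields with first integrals $u_t$ such that $du_t(iY_t)>0$. Differentiating $du_t(Y_t)=0$ gives
$$Y_t(\partial_tu_t)=-(\partial_t\phi_t)\,du_t(iY_t).\tag{1}$$
We will obtain such families by interpolating angles, a device due to Smale [S].

Let $p,q\in\operatorname{int}S$ be such that neither $q-p$ nor $Fq-Fp$ is vertical or zero. Their *crossing number* $w(p,q)$ is the net number of counterclockwise passages of $F_tq-F_tp$ through the two vertical directions, for $t\in[0,1]$. It is odd exactly when $F$ reverses the horizontal order of $p$ and $q$.

An *exchange* is a pair of nonempty finite sets $P,Q\subset\operatorname{int}S$ such that:

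* $x$ is injective on $P\cup Q$ and on $F(P\cup Q)$;
* $P$ lies strictly to the left of $Q$;
* $w(p,q)=-1$ for all $p\in P$ and $q\in Q$.

Then $FQ$ lies to the left of $FP$. The *initial pair* of the exchange consists of the rightmost point of $P$ and the leftmost point of $Q$. Its *final pair* consists of the rightmost point of $FQ$ and the leftmost point of $FP$.

**Proposition 2.** *Suppose that $\tau_F>-\pi$ and $\tau_{F^n}>-(n-1)\pi$ on $S$, for some $n\ge1$. Then:*

1. *$w(p,q)\ge-1$ whenever it is defined.*
2. *There is no sequence of $n$ exchanges in which the final pair of each is the initial pair of the next.*

Part 1 is close to Florio's mean value theorem for torsion [F]. Part 2 will give strict positivity of linking.

*Proof.* **Step 1: two rotating foliations.** For $k=0,\dots,n$ define $\phi_k$ by
$$F^k_*(z,\phi_k(z))=-\pi/2-k\pi .$$
Then $\phi_0=-\pi/2$. The hypotheses give $\phi_{k+1}<\phi_k$ and $\phi_n<-3\pi/2$. Interpolate linearly to obtain $\phi_t$ for $t\in[0,n]$.

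Let $\Omega\Subset\operatorname{int}S$ be an open rectangle containing the finitely many points under consideration. Let $R\Subset\operatorname{int}S$ be a rectangle containing $F^k\Omega$ for $0\le k\le n$. Choose a cutoff $0\le\chi\le1$, compactly supported in $\operatorname{int}S$ and equal to $1$ on all the sets $F^{-k}R$. Put $\tilde\phi_t=-\pi/2+\chi\cdot(\phi_t+\pi/2)$ on $\mathbb C$.

For small $\eta>0$ choose a smooth function $\Gamma$ with $\Gamma'>0$ and $\psi<\Gamma(\psi)<\psi+\pi$, such that
$$\Gamma(-\pi/2)=-\pi/2+\eta,\qquad \Gamma(\psi)=\psi+\pi-\eta\quad\text{for }\psi\le-3\pi/2 .$$
The fields $Y_t=e^{i\tilde\phi_t}$ and $Y'_t=e^{i\Gamma(\tilde\phi_t)}$ have no zeros and are constant outside a disc. By Poincaré–Bendixson, each of their orbits comes from infinity along a straight line.

Extend linear functions from far upstream to first integrals $u_t$ of $Y_t$ and $v_t$ of $Y_t'$, each increasing towards the left of its field. Their level sets are single orbits. Since the angle from $Y_t$ to $Y'_t$ lies in $(0,\pi)$, the function $v_t$ strictly decreases along $Y_t$, and $u_t$ strictly increases along $Y'_t$. Hence $\Phi_t=u_t+iv_t$ is an embedding. Formula (1), with one-sided derivatives at integer times, gives:

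> **(M)** If $p\neq q$ lie in $\Omega$ and $q$ is downstream from $p$ along $Y_t$, then $\partial_t(u_t(q)-u_t(p))>0$. The same holds for $Y'_t$ and $v_t$.

**Step 2: counting crossings.** We claim that, for $p,q\in\Omega$ and $0\le k<n$,
$$\#\{t\in[k,k+1]:u_t(p)=u_t(q)\}=w(F^kp,F^kq)+1\tag{2}$$
whenever the right side is defined.

Let $A_t$ and $B_t$ be continuous arguments of $\Phi_tq-\Phi_tp$ and of $e^{i\pi t}(F_tq-F_tp)$. They are defined on the universal cover of the space of pairs of distinct points of $\Omega$, with tangent directions as limiting pairs. On the tangent direction with angle $\phi_t$ we can normalize $A_t=-\pi/2$ for all $t$, and $B_t=-\pi/2$ for integer $t$.

On $R$, the function $u_k\circ F^{-k}$ is an increasing function of $(-1)^kx$. So at $t=k$ the real parts of our two vectors have the same sign. When these vanish, the imaginary parts have the same sign. The vectors are thus never opposite, and $|A_k-B_k|<\pi$ by connectedness.

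It follows that $A_t$ and $B_t$ make the same net number of vertical passages on $[k,k+1]$. For $B_t$ this number is $w(F^kp,F^kq)+1$. By (M), all passages of $A_t$ are counterclockwise. This proves (2), and hence part 1.

**Step 3: proof of part 2.** Suppose $(P_k,Q_k)$, $0\le k<n$, is such a sequence. By (2), for every $t\in[k,k+1]$ the values of $u_t$ on one of the sets $F^{-k}P_k$, $F^{-k}Q_k$ are all below its values on the other. Let $p_t$ maximize $u_t$ on the lower set, and let $q_t$ minimize it on the upper set. By assumption the two definitions agree at integer times. By (M), ties occur only finitely often. Put
$$d(t)=v_t(q_t)-v_t(p_t).$$

When $p_t$ changes, (M) shows that the new point is downstream from the old one along $Y_t$, so it has smaller $v_t$. When $q_t$ changes, the new point is upstream and has larger $v_t$. Thus $d$ jumps only upwards.

If $d(t)=0$, then $q_t$ is downstream from $p_t$ along $Y'_t$, because $u_t(q_t)>u_t(p_t)$. So $d'(t)>0$ by (M). Consequently $d(0)>0$ implies $d(n)>0$.

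The points $p_t,q_t$ do not depend on $\eta$. As $\eta\to0$ we have $v_0\to u_0=x$, so $d(0)>0$ for small $\eta$. Now consider the preimage under $F^n$ of the segment from $F^np_n$ to $F^nq_n$. It crosses $Y_n$ transversally towards the left. Since $Y'_n=-e^{-i\eta}Y_n$ there, it crosses $Y'_n$ towards the right for small $\eta$. So $d(n)<0$, a contradiction. ∎

## 3. A criterion for right-handedness

Consider a smooth nonsingular flow on $S^3$ with an annular global surface of section $A$, whose return time is bounded away from $0$ and $\infty$. Orient $A$ so that the flow crosses it positively. Assume that $\partial A=\gamma_-+\gamma_+$ as oriented orbits, and that $\operatorname{lk}(\gamma_-,\gamma_+)=1$.

Identify $A$ with $S/\mathbb Z$, preserving orientation, with $\gamma_-$ as the lower boundary. Assume that the return map lifts to a strip map $F$. Let $\lambda$ be the loop formed by the orbit from an interior point $z$ to its first return, followed by the projection of a path in $\operatorname{int}S$ from $Fz$ to $z$. We choose the lift $F$ so that $\operatorname{lk}(\lambda,\gamma_+)=0$.

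**Theorem C.** *The flow is right-handed if the following hold on $S$:*

* *(a) $0<x(Fz)-x(z)<1$;*
* *(b) $\tau_F>-\pi$;*
* *(c) $\tau_{F^n}>-(n-1)\pi$ for some $n$.*

### A linking formula

The isotopy $F_t$ identifies $S^3\setminus\partial A$ with $\operatorname{int}A\times\mathbb R/\mathbb Z$, with orbits $t\mapsto(F_tz,t)$. Let a loop $\alpha$ have degree $m$ in $t$ and degree $a$ in $x$. It is homologous to $m\lambda$ plus $a$ times the core of $A$, and its intersection number with $A$ is $m$. Hence
$$\operatorname{lk}(\alpha,\gamma_+)=a,\qquad\operatorname{lk}(\alpha,\gamma_-)=m-a.\tag{3}$$

Let $\alpha'$ be a disjoint loop with degrees $m',a'$. Let $\operatorname{cr}(\alpha,\alpha')$ be the signed number of crossings between their projections to the $(x,t)$-torus. Then
$$2\operatorname{lk}(\alpha,\alpha')=a(m'-a')+a'(m-a)+\operatorname{cr}(\alpha,\alpha').\tag{4}$$
Indeed, both sides change equally under a crossing change, so we may assume that $\alpha$ is near $\gamma_+$ and $\alpha'$ is near $\gamma_-$. In that case $\operatorname{lk}(\alpha,\alpha')=a'(m-a)$ and $\operatorname{cr}(\alpha,\alpha')=ma'-m'a$.

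### Inscribed polygons

Two arcs of a circle are *nested* if one contains the other. They are *interlaced* if each contains exactly one endpoint of the other.

**Lemma 3.** *Let $I_0,\dots,I_{m-1}$ be positively oriented arcs of $\mathbb R/\mathbb Z$, each starting where the previous one ends, with lengths in $(0,1)$ and total length $a$. Let $J_0,\dots,J_{m'-1}$ be a second such family, of total length $a'$, sharing no endpoint with the first. Let $\mathcal N$ and $\mathcal I$ count the nested and the interlaced pairs $(I_i,J_j)$. Then, for an absolute constant $C$,*
$$a(m'-a')+a'(m-a)-\mathcal N\ \ge\ \frac{\mathcal I^2}{8mm'}-C(m+m').$$

*Proof.* After a small perturbation all vertices are distinct. Cut the circle at a point $o$ which is not a vertex. If $o\notin I$, put $\epsilon(I)=1$ and $\hat I=I$. If $o\in I$, put $\epsilon(I)=-1$ and let $\hat I$ be the complementary arc. Thus $\hat I$ is an interval, and $\epsilon(I)$ records whether the vertex sequence moves right or left across it.

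Let $n_\pm$ count the pairs with $\hat I\cap\hat J\ne\emptyset$ and $\epsilon(I)\epsilon(J)=\pm1$. Then
$$n_+-n_-=\sum_{I,J}\epsilon(I)\epsilon(J)\big(\mathbf 1_{\min\hat I\in\hat J}+\mathbf 1_{\min\hat J\in\hat I}\big).$$
A path on a line crosses a given point a net $0$ or $\pm1$ times. So $|n_+-n_-|\le m+m'$.

Let $D$ count the pairs with opposite signs. Then $D=a(m'-a')+a'(m-a)+O(m+m')$. Let $\mathcal I_o$ count the interlaced pairs with equal signs. A pair with equal signs is nested exactly when $\hat I,\hat J$ are nested. A pair with opposite signs is nested exactly when $\hat I,\hat J$ are disjoint. Hence $\mathcal N=(n_+-\mathcal I_o)+(D-n_-)$, and
$$D-\mathcal N\ge\mathcal I_o-(m+m').$$

Now let $o$ range over $m+1$ points, one just after each vertex of the first family. An interlaced pair contributes to $\mathcal I_o$ whenever $o\in I\cap J$. Fix $J$, and suppose it is interlaced with $k$ arcs $I$. For each $r\ge0$, at most two of the corresponding arcs $I\cap J$ contain exactly $r$ vertices of the first family in their interior. So $J$ contributes at least $(k^2-2k)/4$ to $\sum_o\mathcal I_o$. By Cauchy–Schwarz,
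$$\sum_o\mathcal I_o\ge\frac{\mathcal I^2}{4m'}-\frac{\mathcal I}2 .$$
Thus some $o$ has $\mathcal I_o\ge\mathcal I^2/(8mm')-m'$. ∎

### Proof of Theorem C

By (a) and compactness, all horizontal displacements lie in $[\varepsilon,1-\varepsilon]$ for some $\varepsilon>0$.

Take interior orbit segments $z_i=F^iz$, $0\le i\le m$, and $z'_j=F^jz'$, $0\le j\le m'$. Close the corresponding flow segments by short straight segments in $A$, and suppose that the resulting loops $\alpha,\alpha'$ are disjoint. Moving $z'$ slightly, we may assume that $x(z_i)-x(z'_j)\notin\mathbb Z$ for all $i,j$.

Let $I_i$ and $J_j$ be the projections to $\mathbb R/\mathbb Z$ of $[x(z_i),x(z_{i+1})]$ and $[x(z'_j),x(z'_{j+1})]$. Put
$$e_{ij}=\sum_{k\in\mathbb Z}w(z_i,z'_j+k)+\mathbf 1_{I_i,J_j\text{ nested}} .$$
The horizontal order of $z_i$ and $z'_j+k$ is reversed for exactly one $k$ if the arcs are nested, and for no $k$ otherwise. Proposition 2(1) and parity give $e_{ij}\ge0$. Moreover, if $e_{ij}=0$, the reversed pair, if there is one, has $w=-1$.

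The closing segments contribute $O(m+m')$ to (4). So Lemma 3 yields
$$2\operatorname{lk}(\alpha,\alpha')\ge\sum_{i,j}e_{ij}+\frac{\mathcal I^2}{8mm'}-O(m+m').\tag{5}$$

**Claim.** *Let $M=(n+3)\lceil1/\varepsilon\rceil$. Every block of $M$ consecutive indices $i$ and $M$ consecutive indices $j$ contains a pair that is interlaced or has $e_{ij}\ge1$.*

Suppose not. As no pair is interlaced, consecutive vertices of the second family lie in the same gap between vertices of the first. So the two vertex sets lie in complementary arcs. Choose integer translates $\zeta_i$ of $z_i$ and $\zeta'_j$ of $z'_j$ with
$$b_0<x(\zeta_i)<b_1<x(\zeta'_j)<b_0+1 .$$
Call a step *rising* if $x(\zeta_{i+1})>x(\zeta_i)$, and *falling* otherwise. By (a), $F\zeta_i=\zeta_{i+1}$ at a rising step, and $F\zeta_i=\zeta_{i+1}+1$ at a falling step. The same applies to $\zeta'$. Each maximal run of rising or falling steps has at most $1/\varepsilon$ steps.

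Take the first falling run $i_0\le i<i_1$ of $\zeta$ and the first rising run $j_0\le j<j_1$ of $\zeta'$. Put $P=\{\zeta_i\}_{i_0\le i<i_1}$ and $Q=\{\zeta'_j\}_{j_0\le j<j_1}$. Then $P$ is to the left of $Q$, and $FP$ is to the right of $FQ$. Since all $e_{ij}$ vanish, $(P,Q)$ is an exchange. By monotonicity of the runs, its initial pair is $(\zeta_{i_0},\zeta'_{j_0})$ and its final pair is $(\zeta'_{j_1},\zeta_{i_1}+1)$.

At this final pair, the left sequence $\zeta'$ begins a falling run and the right sequence $\zeta+1$ begins a rising run. So the construction can be repeated. The block is long enough to give $n$ consecutive exchanges, contrary to Proposition 2(2). This proves the claim.

The claim gives $\sum e_{ij}+\mathcal I\ge\lfloor m/M\rfloor\lfloor m'/M\rfloor$. By (5), there are constants $\kappa,C>0$, independent of the orbits, with
$$\operatorname{lk}(\alpha,\alpha')\ge\kappa\,mm'-C(m+m').\tag{6}$$

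For recurrent points on different orbits outside $\partial A$, slide the closing segments along disjoint flow boxes into $A$. This preserves the linking number. As return times are bounded, (6) gives $\ell(p,q)>0$. If one point lies on $\partial A$, use (3) and $\min(a,m-a)\ge\varepsilon m-O(1)$. If both do, use $\operatorname{lk}(\gamma_-,\gamma_+)=1$. This proves (R1).

Let $\gamma\not\subset\partial A$ be a periodic orbit with $k$ returns and Seifert rotation number $\rho$, measured in turns. Let $\alpha$ be $\gamma$ traversed $r$ times. Let $\alpha'$ consist of $rk$ returns of a point so close to $\gamma$ that it follows the linearized flow. Then $\operatorname{lk}(\alpha,\alpha')=r(r\rho+O(1))$, and (6) gives $\rho\ge\kappa k^2$ as $r\to\infty$. For $\gamma_\pm$, apply (3) to nearby orbit segments in the same way. This proves (R2). ∎

## 4. Proof of Theorem A

Assume $K>0$ and $r_+\le2r_-$. By Klingenberg's theorem [K], the injectivity radius of a positively curved two-sphere equals its conjugate radius $r_-$. The next proof is a version of his argument.

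**Lemma 4.** *Every geodesic loop has a point conjugate to its start strictly before its end.*

*Proof.* Two distinct geodesics with common endpoints have total length at least $2r_-$. Otherwise both lie in the injectivity ball around their starting point, where they lift to the same ray.

A counterexample has length at most $r_+$, hence exactly $2r_-$. By Sturm separation, neither of its halves contains a conjugate pair. Moving the base point and the midpoint therefore deforms the two halves smoothly, and their total length has a local minimum at the given loop. By the first variation formula the loop has no corner. Its parallel unit normal field has second variation $-\int K<0$. Replacing this field by Jacobi fields on the two halves can only lower the second variation. This contradicts minimality. ∎

Let $c:\mathbb R/L\mathbb Z\to S^2$ be a shortest closed geodesic. It is simple [CC], and it bounds discs $D_\pm$. A *chord* is a geodesic that enters $D_\pm$ at $c(s)$, making an angle $\theta\in(0,\pi)$ with $\dot c$, and is followed until it leaves. Let $l=l_\pm(s,\theta)$ be its length, $c(s')$ its endpoint, and $\theta'\in(0,\pi)$ its final angle with $\dot c$.

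We use the following facts, due to Birkhoff and to [ABHS1, §2.1 of the arXiv version]. Every geodesic meets $c$, and all chords are finite. The functions $l_\pm$ extend smoothly to $\theta=0,\pi$, where they are the times to the first conjugate point along $\pm\dot c$. The maps $f_\pm(s,\theta)=(s',\theta')$ extend to diffeomorphisms of the closed annulus.

We lift $f_\pm$ to strip maps by requiring $s'=s+l$ at $\theta=0$. Let $f$ be either of them. A tangent vector $(\delta s,\delta\theta)$ determines a normal Jacobi field $J$ along the chord, with
$$(-J,J')(0)=(\sin\theta\,\delta s,\ \delta\theta),\qquad(-J,J')(l)=-(\sin\theta'\,\delta s',\ \delta\theta').$$
The vector $-J+iJ'$ passes counterclockwise through the vertical at each zero of $J$. Its continuous argument at time $l$ lies in the same quadrant as $f_*(z,\psi)+\pi$, where $z=(s,\theta)$ and $\psi=\arg(\delta s+i\,\delta\theta)$. No multiple of $2\pi$ intervenes, as one sees by taking $\psi=\pi/2$ and $\theta\to0$. We obtain two rules at interior points:

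* **(J1)** A composition of $k$ successive maps $f_\pm$ has tilt greater than $(j-k)\pi$, for $j\ge1$, exactly when the corresponding geodesic has at least $j$ conjugate points strictly before its end.
* **(J2)** $f_*(z,0)>-\pi/2$ exactly when the Jacobi field with $J(0)=1$ and $J'(0)=0$ vanishes strictly before the end of the chord.

**Lemma 5.** *Every chord has $l\ge r_-$. If $l=r_-$, its endpoints are conjugate.*

*Proof.* Both statements hold for $\theta=0,\pi$. If the lemma fails, $l$ attains its minimum at an interior chord without conjugate points. Its endpoints can be moved independently along $c$, so it is orthogonal to $c$ at both ends. Since $c$ is a geodesic, the parallel unit normal field has second variation $-\int K<0$, with no boundary terms. The Jacobi field with the same end values has no larger second variation. This contradicts minimality. ∎

**Lemma 6.** *We have $0<s'-s<L$ on $S$. At $\theta=\pi$ we have $s'-s=L-l$.*

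*Proof.* Identify $D_\pm$ with the unit disc so that $c(s)=e^{2\pi is/L}$ and angles along $c$ are preserved. The total turning of a chord equals $2\pi(s'-s)/L-\theta-\theta'$ modulo $2\pi$. Equality holds at $\theta=0$, hence everywhere. At $\theta=\pi$ the turning is $-2\pi l/L$, so $s'-s=L-l$.

Lemma 4, applied to $c$, gives $l<L$ on $\partial S$. So the inequalities hold on $\partial S$. Fix $s$ and suppose that the arc $\theta\mapsto f(s,\theta)$ reaches the vertical over $s+L$. At the first such point, Lemma 1 gives $\tau_f\le0$. By (J1), the corresponding chord is a loop contradicting Lemma 4. The same argument, after rotating the strip by $\pi$, shows that the arc never reaches the vertical over $s$. ∎

Let $A\subset S^3$ be the lift of the annulus of unit vectors along $c$ that point into $D_+$. It is a global surface of section with positively oriented coordinates $(x,y)=(s/2L,\theta)$. Its oriented boundary consists of two orbits with linking number $1$ [FH, §3].

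The return map lifts to $F=f_-f_+$. This lift is normalized as in §3, because as $\theta\to0$ the loop $\lambda$ converges to a path that runs along $\gamma_-$ and back. We check the hypotheses of Theorem C.

**(a)** This follows from Lemma 6.

**(b)** The inequality holds on $\partial S$. At an interior point, if the first chord has length $r_-$, its endpoint is conjugate to its start. Otherwise the first two chords have total length greater than $2r_-\ge r_+$. In either case (J1) gives $\tau_F>-\pi$.

**(c)** The sets $O_n=\{\tau_{F^n}>-(n-1)\pi\}$ are open, and $\partial S\subset O_2$. By (b) and the chain rule, $O_n\cup F^{-1}O_n\subset O_{n+1}$. So the complement $E$ of their union is forward invariant, and compact modulo translations.

Suppose $z\in E$. By (J1), its first $2n$ chords have total length at most $(n+1)r_+\le2(n+1)r_-$, for every $n$. By Lemma 5 the chord lengths tend to $r_-$. Take a limit point in $E$ of the orbit of $z$ modulo translations. All its chords have length $r_-$, so they join conjugate points. By (J1) this point lies in $O_2$, a contradiction. Hence $E$ is empty, and $O_n=S$ for some $n$ by compactness.

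Theorem C now shows that the flow is right-handed.

**Optimality** (compare [DR]). Fix $\delta<1/4$. Choose a smooth function $k$ with $\delta\le k\le1$, equal to $1$ on $[0,1-\varepsilon]$ and to $\delta$ on $[1,\infty)$. Consider the sphere $dr^2+\rho(r)^2d\vartheta^2$ with $\rho'^2=1-\int_0^{\rho^2}k$. Its curvature is $k(\rho^2)$, and its equatorial radius $R\ge1$ tends to $1$ as $\varepsilon\to0$.

For small $\varepsilon$, the conjugate distance $\pi/\sqrt\delta$ along the equator exceeds the length $2\pi R$. For the annulus over the equator, $F$ then has displacement greater than $1$ on the lower boundary. By (3), $\gamma_-$ has negative Seifert rotation number. Thus $\delta_0=1/4$. ∎

*Remark.* The counterexamples of [DR] are stated for $\delta\le1/4$. By Theorem A the endpoint must be excluded, and this can be checked directly. On a non-round sphere of revolution with $1/4\le K\le1$, the identity $\rho'^2=\int_{\rho^2}^{R^2}K\,d(\rho^2)$ gives $R>1$ and $\rho'^2\ge(R^2-\rho^2)/4$. By Clairaut's relation, the longitude advances by at most $2\pi/R<2\pi$ between crossings of the equator. So the figure-eight obstruction of [DR] does not occur.

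## 5. Proof of Theorem B

Normalize $1/4\le K\le1$ and keep the notation of §4, so that $L=\ell_{\min}$. As in [ABHS1], we compare the average action of the return map with the actions of its fixed points. We treat the two discs separately and replace the generating function by a minimum over chords.

Put $p=\cos\theta$. From now on subtract $L/2$ from $s'$, and put $\sigma=l-L/2$. The first variation formula and Lemma 6 give
$$d\sigma=p'\,ds'-p\,ds,\qquad\sigma=p\,(s'-s)\ \text{ on }p=\pm1.\tag{7}$$
In particular $f_\pm$ preserve the area $ds\,dp$. Santaló's formula, with integrals over $\mathbb R/L\mathbb Z\times[-1,1]$, reads
$$2\pi\,\mathrm{Area}-2L^2=\iint(\sigma_++\sigma_-)\,ds\,dp.\tag{8}$$
For either disc, and for $a\in[-1,1]$, define
$$W(a,b)=\min\{\sigma(s,a)+a(s-b)\ :\ s'(s,a)=b\},$$
where $a$ is the initial value of $p$. This function is $L$-periodic in $b$. By (7), it vanishes at $a=\pm1$ and tends uniformly to $0$ as $a\to\pm1$.

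### Step 1: a convex Hamiltonian

A Jacobi field with $J(0)=1$ and $J'(0)=0$ vanishes by time $\pi$. It does so strictly earlier unless $K\equiv1/4$ along the way. By Lemma 5, every chord has $l\ge\pi$, and a chord of length $\pi$ cannot have $K\equiv1/4$. So (J2) gives $f_*(z,0)>-\pi/2$ in the interior. On $\partial S$ we have $f_*(z,0)=0$.

Let $T(s,\theta)=(s+\Lambda(\pi/2-\theta),\theta)$. As $\Lambda\to\infty$, $T_*(z,\pi/2)\to\pi$. By compactness, $G=f\circ T$ has $\tau_G>0$ on $S$ for large $\Lambda$. The shear $T$ is the time-one map of the Hamiltonian $h(p)$ with $h'=\Lambda\arcsin p$ and $h(\pm1)=0$.

The next lemma is an analogue of Moser's theorem on monotone twist maps [M].

**Lemma 7.** *Up to a translation, $G$ is the time-one map of $\dot s=H_p$, $\dot p=-H_s$ for a Hamiltonian $H(t,s,p)$ that is periodic in $s$. The function $H$ is continuous for $|p|\le1$ and vanishes for $p=\pm1$. For $|p|<1$ it is smooth, $H_p$ is bounded, and $H_{pp}\ge c_0>0$.*

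*Proof.* Work first in the coordinates $(s,\theta)$. Define $\phi_1<-\pi/2$ by $G_*(z,\phi_1(z))=-\pi/2$. Interpolate linearly from $\phi_0=-\pi/2$, and put $Y_t=e^{i\phi_t}$. These fields point strictly downwards on $\partial S$.

Let $0<t<1$, and follow $-Y_t$ from the lower boundary. This curve has tangent argument less than $\pi/2$, and its image under $G$ has tangent argument greater than $\pi/2$. By Lemma 1, the curve never passes to the left of its starting point, and the image never passes to the right of its own. Since $G$ has bounded displacement, the curve is bounded. By Poincaré–Bendixson it reaches the upper boundary. So for every $t\in[0,1]$ the orbits of $Y_t$ foliate $S$ by arcs joining the two boundary lines.

Let $s_t$ be a first integral, increasing from left to right, such that the area between two leaves is twice the difference of their values. Take $s_0=s$. Define $p_t$ by integrating $ds_t\wedge dp_t=ds\wedge dp$ along the leaves, with $p_t=1$ on $\theta=0$. Then $p_t=-1$ on $\theta=\pi$.

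The maps $(s_t,p_t)$ form an area-preserving isotopy from the identity to a translate of $G$. Its Hamiltonian is constant on each boundary line and satisfies $H_p=\partial_ts_t$. By (1) and compactness, $H_{pp}=Y_t(\partial_ts_t)/Y_t(p_t)$ has a positive lower bound. Adding functions of $t$ to $s_t$ and to $H$ makes both boundary values of $H$ zero. ∎

The action $\int_0^1(pH_p-H)\,dt$ satisfies (7) for the time-one map of $H$. The function $\sigma\circ T+ph'-h$ satisfies (7) for $G$. Their difference is therefore constant, and it equals plus or minus the translation on $p=\pm1$. So the translation is zero and the two functions agree. Integrating by parts in $p$ gives
$$\iint\sigma\,ds\,dp=-2\iiint H\,dt\,ds\,dp+2L\int_{-1}^1h\,dp.\tag{9}$$

### Step 2: value functions

Orbits with $|p(0)|\le a_*<1$ stay in a compact part of $\{|p|<1\}$. Extend $H$ from a neighbourhood of that part to a smooth Hamiltonian with $H_{pp}>0$ that is quadratic for large $|p|$. Let $\mathcal L$ be its Lagrangian. For $|a|\le a_*$ put
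$$U_a(t,b)=\min_{\gamma(t)=b}\int_0^t(\mathcal L-a\dot\gamma)\,dt',$$
where $\gamma(0)$ is free. We use the following standard facts [CS, Ch. 6]:

* Minimizers exist and are orbits with initial momentum $a$.
* $U$ is continuous in $(a,t,b)$ and Lipschitz in $(t,b)$.
* Wherever $\partial_bU_a$ exists, every minimizer ends with momentum $P_a=a+\partial_bU_a$.
* $\partial_tU_a=-H(t,b,P_a)$ almost everywhere.

By the first fact, $U_a$ does not depend on the extension, and
$$U_a(1,b)=W(a,b)-h(a).$$
In particular $W$ is continuous. We set $U_{\pm1}=0$ and $P_{\pm1}=\pm1$.

We claim that $P_a\le P_{\tilde a}$ for $a<\tilde a$. Let $\gamma,\tilde\gamma$ be corresponding minimizers ending at $(t,b)$. Testing each problem with the other curve gives $(\tilde a-a)(\tilde\gamma(0)-\gamma(0))\le0$. Equality would make $\gamma$ a minimizer for both values, which its initial momentum forbids. The curves cannot meet at an interior time, since exchanging their final parts would give a minimizer with a corner. So $\tilde\gamma<\gamma$ on $[0,t)$, and $\dot{\tilde\gamma}(t)\ge\dot\gamma(t)$. The claim follows.

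### Step 3: the area estimate

This step adapts Ivanov's proof of the filling minimality of Finsler discs [I]. Let $N$ be a power of $2$, let $\Delta=2/N$, and put $a_i=-1+i\Delta$. Write $U_i,P_i,W_i$ for the functions at $a=a_i$. Primes on $U,V,W$ denote $\partial_b$. The trapezoid rule gives
$$-2\iiint H=\sum_i\iint\partial_t(U_i+U_{i+1})\,(\Delta+U'_{i+1}-U'_i)\,dt\,db+\mathcal E_N,$$
where, by convexity and Step 2,
$$\mathcal E_N\ge\frac{c_0}6\sum_i\iint(P_{i+1}-P_i)^3\,dt\,db\ge0.\tag{10}$$

The terms $\partial_tU_i\,U_i'$ telescope. Stokes' theorem for Lipschitz functions gives
$$\iint(\partial_tU_i\,U'_{i+1}-\partial_tU_{i+1}\,U'_i)\,dt\,db=\frac12\int(U_i+U_{i+1})(U'_{i+1}-U'_i)\,db\,\Big|_{t=1}.$$
Substitute these identities into (9). The terms containing $h$ cancel as $N\to\infty$, leaving
$$\iint\sigma=\sum_i\int(W_i+W_{i+1})\Big(\Delta+\frac{W'_{i+1}-W'_i}2\Big)db+\mathcal E_N+o(1).\tag{11}$$

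Now write $W=W_+$, $V(a,b)=W_-(-a,b)$ and $Z=W+V$. By Step 2,
$$\mu_i=\Delta+W'_{i+1}-W'_i\ge0,\qquad\nu_i=\Delta-V'_{i+1}+V'_i\ge0 .$$
The bilinear form
$$B(W,V)=\sum_i\int(W_i+W_{i+1})(V'_{i+1}-V'_i)\,db=\sum_i\int(W_iV'_{i+1}+V_iW'_{i+1})\,db$$
is symmetric. So $B(W,W)-B(V,V)=B(Z,W-V)$. Adding (11) for the two discs and using (8), we obtain
$$2\pi\,\mathrm{Area}-2L^2=\frac12\sum_i\int(Z_i+Z_{i+1})(\mu_i+\nu_i)\,db+\mathcal E_N^++\mathcal E_N^-+o(1).\tag{12}$$

### Step 4: $Z\ge0$

Suppose $Z$ attains its minimum at $(a,b)$ with $|a|<1$. Choose any minimizing chords for $W_+(a,b)$ and $W_-(-a,b)$. Let $s_\pm$ be their starting points and $p'_\pm$ their final momenta.

Deform each minimizing curve of Step 2 to $\gamma(t)+t(\tilde b-b)$. This gives smooth functions touching $W$ and $V$ from above at $(a,b)$. Their gradients there are
$$(s_+-b,\ p'_+-a)\qquad\text{and}\qquad(b-s_-,\ p'_-+a).$$
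At a minimum of $Z$ these sum to zero, so $s_+=s_-$ and $p'_+=-p'_-$.

The two chords therefore have the same endpoints, with opposite velocities at both. They form a closed geodesic of length $L+\sigma_++\sigma_-=L+Z(a,b)$. Since $L=\ell_{\min}$, we get $Z(a,b)\ge0$. As $Z$ vanishes for $a=\pm1$, it follows that $Z\ge0$ everywhere. Letting $N\to\infty$ in (12) proves $L^2\le\pi\,\mathrm{Area}$.

### Step 5: equality

Zoll metrics give equality, by Weinstein [W]. Conversely, suppose that equality holds. Then each nonnegative term in (12) tends to zero.

Consider $D_+$. By (10), for almost every $(t,b)$ the momenta $P_a(t,b)$ with $a$ dyadic are dense in $[-1,1]$. So every interior orbit of $H$ is a limit of minimizers, and is itself a minimizer on $[0,1]$. Thus every chord in $D_+$ is minimizing.

It follows that, for almost every $b$, the vertical over $b$ meets $f_+(\{p=a_i\})$ only at momentum $a_i+W_i'(b)$. It therefore meets $f_+(\{a_i<p<a_{i+1}\})$ in an interval of length $\mu_i(b)$. Since $f_+$ preserves area,
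$$0=\lim_{N\to\infty}\frac12\sum_i\int(Z_i+Z_{i+1})\,\mu_i\,db=\iint Z\big(p,s'(s,p)\big)\,ds\,dp .$$
The map $(s,p)\mapsto(p,s'(s,p))$ is onto, so $Z\equiv0$.

Step 4 now applies at every interior point. It shows that every chord in $D_+$ lies on a closed geodesic of length $L$. Every geodesic other than $c$ contains such a chord, so the metric is Zoll. ∎
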